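\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\GG{\mathcal{G}}
\def\JJ{\mathcal{J}}
\def\KK{\mathcal{K}}
\def\CC{\mathcal{C}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}
\def\fz{\mathfrak{z}}
\def\OR{\mathrm{OR}}

\begin{document}

\title[Resolution of arithmetic schemes]{Resolution of singularities of
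arithmetic schemes by reduction to positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce resolution of singularities in mixed characteristic, in all
dimensions, to Hironaka's order reduction statement for smooth varieties of
positive characteristic. If that statement holds over $\FF_p$ for every $p$,
then every reduced quasi-projective scheme over $\ZZ$ has a resolution which is
an isomorphism over its regular locus, and every ideal on a regular one is
principalized by blow-ups with regular centers. No functoriality is assumed.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we derive resolution of singularities in mixed characteristic from
a statement about smooth varieties of positive characteristic. We begin with the
setting and with the statement in question.

Let $A$ be a Dedekind domain whose quotient field $K\neq A$ has characteristic
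zero. Suppose that the residue fields of $A$ at its maximal ideals are perfect
of positive characteristic. The main examples are $\ZZ$ and the rings of
integers of number fields and of $p$-adic fields.

Let $M$ be a smooth variety over a perfect field $k$. A {\it marked ideal}
$(J,b)$ on $M$ consists of a nonzero ideal sheaf $J$ and a positive integer $b$.
One may blow up a smooth center along which $J$ has order at least $b$, and
divide the pull-back of $J$ by the $b$-th power of the exceptional ideal. We
write $\OR(k)$, for {\it order reduction}, for the assertion that finitely many
such steps always suffice to make the order less than $b$ everywhere. The
constructive proofs of resolution in characteristic zero are organized around
this assertion.

\begin{theorem}[{\cite{Hi}, see \cite[3.69]{Ko}}]\label{char0}
If $k$ has characteristic zero, then $\OR(k)$ holds.
\end{theorem}

Much later work seeks to carry results of this kind to other characteristics.
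For defectless maps of surfaces along a valuation, Cutkosky and Piltant
\cite{CuP} obtain monomial forms in positive characteristic, and Ghezzi and
Kashcheyeva \cite{GK} obtain toroidal forms of generating sequences. Such
results start from regular models. In higher dimension the existence of these
models is the first obstacle.

Resolution in positive characteristic and resolution in mixed characteristic
have been separate problems. In mixed characteristic it is known in dimension
two \cite{Ab,Li} and in dimension three \cite{CP}. In positive characteristic,
Perry and Schreieder \cite{PS} have recently sketched a proof for $p$ large
relative to the dimension, and they report an anonymous Lean project containing
a proof for all $p$. See also the preprint \cite{Ti}. We know of no earlier
result that derives resolution in mixed characteristic from a statement over
fields. The closest reduction theorems do not change the characteristic. Temkin
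\cite{Te} passes from varieties to quasi-excellent schemes of characteristic
zero, and Cossart, Piltant and Schober \cite{CPS} deduce principalization from
an order reduction hypothesis for hypersurfaces.

Our main result is the following. The definitions are made precise in Section
\ref{statement}.

\begin{theorem}[Theorem \ref{main}]\label{intro-main}
Assume that $\OR(k)$ holds for the residue field $k$ of every maximal ideal of
$A$.
\begin{itemize}
\item[(1)] Every reduced quasi-projective $A$-scheme has a projective resolution
of singularities which is an isomorphism over its regular locus.
\item[(2)] Every nonzero ideal on a connected regular quasi-projective
$A$-scheme becomes the ideal of a divisor with simple normal crossing support
after finitely many blow-ups with regular centers.
\item[(3)] Every smooth projective $K$-variety is the generic fiber of a regular
flat projective $A$-scheme whose reduced closed fibers have simple normal
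crossings.
\end{itemize}
\end{theorem}

For $\ZZ$ and for rings of integers of number fields, the hypothesis follows
from $\OR(\FF_p)$ for all $p$. The theorem is an implication, and we do not
prove its hypothesis. The statement $\OR(k)$ asks for more than the existence of
smooth models, and we have not verified that the announcements quoted above
provide it. We use nothing about how the blow-ups in $\OR(k)$ are chosen. In
particular, they need not be canonical or functorial.

We now describe the proof. After resolving the generic fiber, we may assume that
the singularities of $X$ lie over a prime of $A$, with uniformizer $\pi$. They
depend on $X$ modulo a high power of $\pi$, and this thickening need not be a
scheme of characteristic $p$. Moreover, there is no derivation in the direction
of $\pi$. We deal with the first difficulty by removing one power of $\pi$ at a
time, choosing a new ambient variety of characteristic $p$ at each step.

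In Section \ref{transforms} we show that certain transforms of a closed
subscheme do not depend on the regular ambient scheme, or even on its
characteristic. Independence of the embedding is a familiar theme over a field
\cite{BEV}, and the description we use is related to the derived blow-ups of
\cite{KR}. It immediately gives principalization of ideals that contain a power
of $\pi$ (Theorem \ref{verticalideals}).

To resolve $X$ we lower its largest embedding dimension $m$. In Section
\ref{embdim} we describe the points of embedding dimension $m$ by a global
marked ideal, following the idea of Hironaka's idealistic exponents \cite{Hi2}.
In Section \ref{normal} we restrict that marked ideal to a divisor of
characteristic $p$. The missing derivation is replaced by a variant of Buium's
$p$-derivations \cite{Bu}. Such maps were introduced in \cite{DKRZ,Sa}, and they
give regularity criteria in mixed characteristic \cite{HJ,Sa}. What we need in
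addition is their compatibility with blow-ups (Theorem \ref{coefficient}).

Section \ref{special} contains the main step. Two applications of $\OR(k)$
produce blow-ups whose total exceptional equation $G$ satisfies $\pi\mid G^2$ at
every remaining point of embedding dimension $m$. On the other hand, an estimate
of the type used in N\'eron smoothening \cite[Chapter 3]{BLR} shows that $G$
divides a fixed power of $\pi$ at these points, however often the step is
repeated. Hence the embedding dimension eventually drops. Sections
\ref{crossings} and \ref{final} add normal crossings and complete the proof.

\section{Statement of the result}\label{statement}

All schemes are quasi-projective over $A$, over a localization of $A$, or over a
field. In particular they are excellent. A variety is an integral scheme over a
field. A closed subscheme of an $A$-scheme is {\it vertical} if its ideal
contains a nonzero element of $A$. An integral subscheme which is not vertical
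is {\it horizontal}.

Let $W$ be a regular scheme. A finite family $E=(E_j)$ of effective Cartier
divisors is an {\it snc family} if, at every point, the equations of the members
through that point form part of a regular system of parameters (r.s.p.). We then
call $(W,E)$ a {\it pair} and $E$ its {\it boundary}. Empty members are allowed.

A {\it center} is a connected, regular, nowhere dense closed subscheme
$C\subset W$. It may have codimension one. We denote its ideal by $\fc$. We say
that $C$ has {\it normal crossings} with $E$ if at each point of $C$ some r.s.p.\
contains both a set of generators of $\fc$ and the equations of the members of
$E$ through the point. The blow-up $W'\to W$ of $C$ is then {\it admissible}.

We write $\fz=\fc\OO_{W'}$, and $z$ for a local generator of $\fz$. Let $e_j$ be
an equation of $E_j$. The boundary of $W'$ consists of $V(z)$ and of the
divisors $E_j'$, where $E_j'=V(e_j/z)$ if $C\subset E_j$, and $E'_j=V(e_j)$
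otherwise. It is again an snc family. For a sequence of blow-ups
\begin{equation}\label{sequence}
W_n\to\dots\to W_1\to W_0=W
\end{equation}
with centers $C_i\subset W_i$, we denote by $\GG_i$ the product of the
pull-backs to $W_i$ of the first $i$ exceptional ideals.

Let $J$ be an ideal which is nonzero on every component of $W$, and let
$b\geq1$. Put $\Sing(J,b)=\{x\mid J_x\subset\fm_x^b\}$. The sequence
(\ref{sequence}) is {\it permissible} for $(J,b)$ if $C_i\subset\Sing(J_i,b)$
for all $i<n$, where
$$J_i=\GG_i^{-b}\cdot J\OO_{W_i}.$$
A {\it resolution} of $(J,b)$ is a permissible sequence of admissible blow-ups
with $\Sing(J_n,b)=\emptyset$.

\begin{definition}
Let $k$ be a perfect field. We say that $\OR(k)$ holds if, for every pair
$(M,E)$ with $M$ a smooth quasi-projective $k$-variety, every marked ideal on
$M$ has a resolution.
\end{definition}

If $k$ is finite of characteristic $p$, then $\OR(\FF_p)$ implies $\OR(k)$,
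because a smooth $k$-variety is a smooth $\FF_p$-variety.

{\it From now on we assume $\OR(k)$ for the residue field of every maximal ideal
of $A$.} We will prove the following statements.

\begin{itemize}
\item[(1)] Let $X$ be a reduced quasi-projective $A$-scheme. There is a
projective birational morphism $X'\to X$, with $X'$ regular, which is an
isomorphism over the regular locus. The preimage of the singular locus is the
union of an snc family.

\item[(2)] Let $W$ be a connected regular quasi-projective $A$-scheme and let
$I\neq0$ be an ideal on $W$. There is a composition $W'\to W$ of blow-ups with
regular centers lying over $V(I)$ such that $I\OO_{W'}$ is the ideal of a
divisor supported on an snc family.

\item[(3)] Let $Y$ be a smooth projective $K$-variety. There is a regular flat
projective $A$-scheme with generic fiber $Y$ in which each closed fiber is
supported on an snc family.
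\end{itemize}

In characteristic zero we use Theorem \ref{char0} with $b=1$. We also use
Hironaka's theorem \cite{Hi} that a $K$-variety becomes smooth after finitely
many blow-ups with centers lying over its singular locus.

\begin{remark}\label{localize}
A sequence of admissible blow-ups of $W\otimes A_{\mathfrak p}$ with centers in
the closed fibers extends to a sequence of admissible blow-ups of $W$, and it
changes nothing over the other primes. So a problem which concerns finitely many
closed fibers can be treated one prime at a time, over a discrete valuation
ring.
\end{remark}

\section{Transforms of a closed subscheme}\label{transforms}

Let $X\subset W$ be a closed subscheme with ideal $I$, and let $W'\to W$ be the
blow-up of a center $C\subset X$. For $w=1,2$, the {\it transform of weight $w$}
of $X$ is
$$X^{(w)}=V(I\OO_{W'}:\fz^w)\subset W'.$$
The strict transform of $X$ is contained in $X^{(2)}$, and
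$X^{(2)}\subset X^{(1)}$. The ideal of $X^{(1)}$ is $\fz^{-1}I\OO_{W'}$.

\begin{lemma}\label{nc}
A center $C$ has normal crossings with $E$ if and only if the members of $E$
which do not contain $C$ cut out an snc family on $C$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Conversely, at a point of $C$ the equations
of the members containing $C$ lie in $\fc$ and are independent in $\fm/\fm^2$.
So they extend to a minimal set of generators of $\fc$. By assumption, the
equations of the other members extend to a lift of an r.s.p.\ of $C$. The two
sets together form an r.s.p.\ of $W$.
\end{proof}

\begin{lemma}\label{transfer}
Let $X$ be a closed subscheme of two pairs $(W,E)$ and $(W^*,E^*)$, with
$E_j\cap X=E_j^*\cap X$ as schemes for all $j$. Let $C\subset X$ be a center in
both. Then $C$ has normal crossings with $E$ if and only if it has normal
crossings with $E^*$. In that case, for $w=1,2$, the two transforms of weight
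$w$ are isomorphic over $X$. The isomorphism respects their intersections with
all members of the new boundaries, including the exceptional divisors.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{nc}. For the rest, we describe the
transforms in terms of the ideal $\fa=\fc/I$ of $C$ in $X$.

The ideal $\fc$ is locally generated by a regular sequence, so
$W'=\Proj\Sym\fc$ and $\OO(1)=\fz$. The closed subscheme $\Proj\Sym\fa$ is the
zero scheme of the composite
$I\otimes\OO_{W'}\to\fc\otimes\OO_{W'}\to\fz$. Hence
$$X^{(1)}=\Proj\Sym\fa.$$
Let $q:\fa\otimes\OO_{X^{(1)}}\to\OO(1)$ be the universal quotient, and let
$\iota:\OO(1)\to\OO_{X^{(1)}}$ be the restriction of $\fz\to\OO_{W'}$. The map
$q$ is surjective, and $\iota q$ is induced by $\fa\subset\OO_X$. So $\iota$
depends only on $X$ and $C$. Its image defines the intersection with the
exceptional divisor, and the annihilator of its image defines $X^{(2)}$.

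Let $\fa_j$ be the ideal of $E_j\cap X$ in $X$. If $\fa_j\subset\fa$, then
$E_j'\cap X^{(1)}$ is the zero scheme of $q(\fa_j)$. Otherwise it is the
preimage of $E_j\cap X$. None of these descriptions involves $W$.
\end{proof}

Consider a sequence of admissible blow-ups of $W^*$ whose centers lie in the
successive transforms of weight $w$ of $X$. By Lemma \ref{transfer} and
induction, the same centers define a sequence of admissible blow-ups of $W$,
with the same transforms, provided they are nowhere dense in the blow-ups of
$W$. This is automatic when $W$ is flat over $A$ and the centers are vertical.
We say that we {\it transfer} the sequence to $W$.

The next lemma supplies the auxiliary pairs.

\begin{lemma}\label{embedding}
Let $A$ be a discrete valuation ring with uniformizer $\pi$ and residue field
$k$. Let $X$ be a closed subscheme of a pair $(W,E)$, with nonempty closed
fiber. Let $L$ be a line bundle on $X$, and let $u\in\Gamma(L)$ and
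$g\in\Gamma(L^{-1})$ satisfy $ug=\pi$. Then there are a closed embedding of $X$
in a connected pair $(W^*,E^*)$ and a divisor $D\subset W^*$ such that
\begin{itemize}
\item[1)] $E_j^*\cap X=E_j\cap X$ for all $j$;
\item[2)] $D$ is a smooth $k$-variety, of dimension as large as we wish, on
which $E^*$ cuts out an snc family;
\item[3)] $D\cap X$ is the zero scheme of $u$, and it is nowhere dense in $D$.
\end{itemize}
In particular, if $\pi\OO_X=0$, then taking $u=g=0$ embeds $X$ in the pair
$(D,E^*|_D)$.
\end{lemma}

\begin{proof}
Put $L_j=\OO(E_j)|_X$. Every line bundle on $X$ is a difference of globally
generated ones. So $X$ is a closed subscheme of an open subset $P$ of a product
of projective spaces over $A$ to which $L$ and the $L_j$ extend. Take $N\geq1$.
In the total space of the vector bundle
$L\oplus L^{-1}\oplus\bigoplus_jL_j\oplus\OO^N$ over $P$, with fiber coordinates
$(y,y',(t_j),s)$, put
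$$W^*=V(yy'-\pi),\qquad E_j^*=V(t_j),\qquad D=V(y).$$
Locally $W^*$ is smooth over $A[y,y']/(yy'-\pi)$, so it is regular and flat over
$A$. Its generic fiber is connected. The divisor $D$ is a vector bundle over the
closed fiber of $P$. We embed $X$ by means of $u$, $g$, the canonical sections
of the $L_j$, and $s=0$.
\end{proof}

\begin{theorem}\label{verticalideals}
Let $(W,E)$ be a pair with $W$ flat over $A$, and let $J$ be an ideal which
contains a nonzero element of $A$. Then $(J,1)$ has a resolution.
\end{theorem}

\begin{proof}
By Remark \ref{localize} we may assume that $A$ is a discrete valuation ring and
that $\pi^N\in J$. We use induction on $N$. If $J=\OO_W$ there is nothing to
prove.

Otherwise, embed $Z=V(J+(\pi))$ in a pair $(D,E^*|_D)$ as in Lemma
\ref{embedding}. Apply $\OR(k)$ to the ideal of $Z$ in $D$, with $b=1$, and
transfer the sequence to $W$. The transform of weight one of $Z$ becomes empty.
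So we have resolved $(J+(\pi),1)$, and the sequence is also permissible for
$(J,1)$.

At every point of $V(J_n)$, the element $\pi$ generates $\GG_n$. Since
$\pi^N\in\GG_nJ_n$, it follows that $\pi^{N-1}\in J_n$. Now apply the inductive
assumption to $J_n$.
\end{proof}

\begin{remark}
Transforms of weight one do not by themselves improve a horizontal subscheme.
The hypersurface $yx_1+\pi x_2=0$ has smooth generic fiber. After blowing up
$V(x_1,x_2,\pi)$, the same singular equation reappears in the $\pi$-chart. This
is the reason for using weight two below.
\end{remark}

\section{Behavior of the embedding dimension under blow-ups}\label{embdim}

From here through Proposition \ref{round}, $A$ is a discrete valuation ring with
uniformizer $\pi$ and residue field $k$ of characteristic $p$. A {\it point}
means a closed point of the closed fiber. A connected regular scheme has the
same dimension at all of its points, and so do its blow-ups.

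We write $e(X,x)=\dim\fm_x/\fm_x^2$ for the embedding dimension, and
$\Sigma_m(X)$ for the set of points with $e(X,x)\geq m$. A center {\it lies in}
$\Sigma_m(X)$ if it is vertical and all of its points do. For a sequence of
blow-ups, $X_i$ denotes the iterated transform of weight two.

Let $C$ be a vertical center in a regular scheme. We will use the following
fact:
\begin{equation}\label{ordertwo}
f\in\fm_x^2\ \text{ for all points } x\in C
\quad\Longrightarrow\quad f\in\fc^2.
\end{equation}
Indeed, $f\in\fc$, and $\fc/\fm_x\fc$ injects into $\fm_x/\fm_x^2$. So the class
of $f$ in the vector bundle $\fc/\fc^2$ vanishes at every closed point of the
variety $C$, and it is zero.

\begin{lemma}\label{localform}
Let $X\subset W$ have ideal $I$, and let $C\subset X$ be a vertical center at
all of whose points $X$ has embedding dimension $m$. Let $x$ be a point of $C$.
Let $\ell=(\ell_1,\dots,\ell_c)$ be elements of $I$ which form part of an r.s.p.\
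at $x$, such that $V=V(\ell)$ has dimension $m$ at $x$. Then near $x$ we have
$I=(\ell,f)$ for a family $f$ of elements of $\fc^2$. For any such presentation,
$$X^{(2)}=V(\ell/z,\ f/z^2).$$
In particular $X^{(2)}$ lies in the strict transform $V(\ell/z)$ of $V$, so its
embedding dimension over $C$ is at most $m$.
\end{lemma}

\begin{proof}
The ideal $I\OO_V$ has order at least $2$ at the points of $C$ near $x$. The
first assertion follows from (\ref{ordertwo}) applied on $V$. Put $\ell'=\ell/z$
and $f'=f/z^2$. Then $I\OO_{W'}=z\cdot(\ell',zf')$. Since $z$ is a
nonzerodivisor modulo $(\ell')$, we have $(\ell',zf'):z=(\ell',f')$.
\end{proof}

The next lemma is the first order case of Giraud's lemma \cite{Gi}.

\begin{lemma}\label{giraud}
Let $V_i\to V$ be a sequence of blow-ups of centers, starting from a regular
scheme. Let $G$ generate $\GG_i$ at a point $x$, and let $\delta$ be a
derivation of $\OO_V$ near the image of $x$. Then $G\delta$ is a derivation of
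$\OO_{V_i,x}$, and $\delta G\in\OO_{V_i,x}$. If $f\in\OO_V$ and $f=G^2f_i$ with
$f_i\in\OO_{V_i,x}$, then
\begin{equation}\label{giraudformula}
\frac{\delta f}{G}=(G\delta)(f_i)+2f_i\,\delta G.
\end{equation}
This function is regular at $x$, and it vanishes at $x$ if $f_i\in\fm_x^2$.
\end{lemma}

\begin{proof}
The assertions are unchanged when $G$ is multiplied by a unit. Suppose that the
first two hold for $\delta_i=G\delta$, and consider the chart of the next
blow-up given by $z\in\fc$. For $y\in\fc$ we have
$$(z\delta_i)(y/z)=\delta_iy-(y/z)\,\delta_iz,\qquad
\delta(zG)=z\,\delta G+\delta_iz.$$
Both are regular, so the first two assertions follow by induction. Formula
(\ref{giraudformula}) is the Leibniz rule, and a derivation maps $\fm_x^2$ into
$\fm_x$.
\end{proof}

\begin{proposition}\label{represent}
Let $W$ be connected and regular, and let $D\subset W$ be a closed smooth
$k$-variety of codimension $\epsilon\in\{0,1\}$. Let $X\subset W$ be a closed
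subscheme such that $Z=X\cap D$ is nowhere dense in $D$. Suppose that
$m-\epsilon<\dim D$ and that $e(Z,x)\leq m-\epsilon$ at all points of $Z$.

Then there is an ideal $\JJ$ on $W$, with $\JJ\OO_D\neq0$, which has the
following property. Consider a permissible sequence for $(\JJ,2)$ whose centers
lie in the strict transforms $D_i$ of $D$. Then its centers lie in
$\Sigma_m(X_i)$, and for each $i$ the set of points of $D_i\cap\Sing(\JJ_i,2)$
is $D_i\cap\Sigma_m(X_i)$.
\end{proposition}

\begin{proof}
A bar denotes restriction to $D$. Let $I$ be the ideal of $X$, and put
$c=\dim D-m+\epsilon\geq1$. Let $\bar\KK\subset\OO_D$ be generated by $I\OO_D$
and by the minors of size $c+1$ of the Jacobian matrix of a set of its
generators. By the invariance of the Fitting ideals of $\Omega_{Z/k}$, this
ideal is well defined globally. Let $\KK$ be its preimage in $\OO_W$, and put
$$\JJ=\{g\in I\mid d\bar g\in\bar\KK\,\Omega_{D/k}\}.$$
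This is the kernel of an $\OO_W$-linear map
$I\to\Omega_{D/k}/\bar\KK\Omega_{D/k}$, so it is a coherent ideal. It contains
$I^2$, so $\JJ\OO_D\neq0$.

We work over a neighborhood of a point $x_0\in D$. Suppose first that
$x_0\notin Z$ or $e(Z,x_0)<m-\epsilon$. Then $\JJ=I$ has order at most one at
$x_0$, and $x_0\notin\Sigma_m(X)$. No center meets the fiber over $x_0$, and
there is nothing to prove.

Now suppose that $e(Z,x_0)=m-\epsilon$. Choose $\ell_1,\dots,\ell_c\in I$ and a
basis $(\partial_a)$ of the derivations of $\OO_D$ such that
$\partial_a\bar\ell_a=1$ for $a\le c$, and $\partial_a\bar\ell_b=0$ for
$a\neq b$. Complete $\ell$ to a set of generators $(\ell,f)$ of $I$. From each
member of $f$ subtract $\sum_{a\le c}\gamma_a\ell_a$, where $\gamma_a$ lifts
$\partial_a\bar f$. After this change,
\begin{equation}\label{normalized}
\partial_a\bar f\in(\bar\ell)\quad\text{for }a\leq c.
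\end{equation}
Row reduction of the Jacobian matrix gives
$\bar\KK=(\bar\ell,\bar f,\partial\bar f)$, where $\partial$ runs over all
derivations. Hence $\sum\alpha_a\ell_a+\sum\beta f$ lies in $\JJ$ exactly when
all $\alpha_a$ lie in $\KK$. Thus
$$\JJ=(f)+\KK\cdot(\ell).$$

On $W_i$ let $G$ be a local generator of $\GG_i$, and put $\ell'=\ell/G$,
$f'=f/G^2$ and $\KK'=G^{-1}\KK\OO_{W_i}$. We prove by induction on $i$ that
\begin{itemize}
\item[a)] $\ell'$, $f'$ and $\KK'$ are regular, and $X_i=V(\ell',f')$;
\item[b)] $\bar\ell'$ is part of an r.s.p.\ of $D_i$ at each of its common
zeros.
\end{itemize}
This holds for $i=0$. Assume it for $i$. We claim that for a point $x\in D_i$
the following are equivalent:
$$\text{(i) }\JJ_i\subset\fm_x^2;\qquad
\text{(ii) }\ell'\subset\fm_x\text{ and }f'\subset\fm_x^2;\qquad
\text{(iii) }x\in\Sigma_m(X_i).$$

We have $\JJ_i=(f')+\KK'\cdot(\ell')$ and $\ell'\subset\KK'$. So (i) implies
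(ii). If (ii) holds, then Lemma \ref{giraud} on $D_i$ shows that
$\KK'\subset\fm_x$, and (i) follows. By b), the scheme $V(\ell')$ is regular of
dimension $m$ at its points on $D_i$. So (ii) implies (iii).

If (iii) holds, then $\ell'\subset\fm_x$, and each member of $f'$ has the form
$\sum\gamma_a\ell'_a+h$ with $h\in\fm_x^2$. Restrict this to $D_i$ and apply
$G\partial_a$, where $a\le c$. We have
$$(G\partial_a)(\bar\ell'_b)
=\partial_a\bar\ell_b-\bar\ell_b'\,\partial_aG,$$
so the result is congruent to $\bar\gamma_a$ modulo the maximal ideal. By
(\ref{giraudformula}) and (\ref{normalized}), the result also lies in
$(\bar\ell',\bar f')$. Hence $\gamma_a\in\fm_x$, and (ii) holds. This proves the
claim.

Condition (ii) holds at all points of the next center. So that center lies in
$\Sigma_m(X_i)$, and $\KK'\subset\fc$. By (\ref{ordertwo}) we have
$f'\subset\fc^2$. Lemma \ref{localform} now gives a) for $i+1$. Statement b)
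persists because the new $V(\bar\ell')$ is the strict transform of a regular
subscheme containing the center.
\end{proof}

\section{Normal derivatives}\label{normal}

Let $W$ be connected and regular, and let $D\subset W$ be a divisor which is a
smooth $k$-variety. Our goal is to express $D\cap\Sing(\JJ,2)$ by a marked ideal
on $D$.

Let $\Spec R$ be an affine open set on which $D$ has an equation $u$, and put
$B=R/uR$. Write $p=u\eta$ in $R$, and put
$$\lambda=\bar\eta^{\,p}\in B,\qquad
P(s,t)=\frac{(s+t)^p-s^p-t^p}{p}\in\ZZ[s,t].$$

\begin{definition}
A {\it normal derivative} is a map $\varphi:R\to B$ such that $\varphi(u)=1$ and
\begin{align*}
\varphi(ab)&=\bar a^p\varphi(b)+\bar b^p\varphi(a),\\
\varphi(a+b)&=\varphi(a)+\varphi(b)-\lambda P(\bar a,\bar b).
\end{align*}
\end{definition}

Thus $\varphi$ is a Frobenius--Witt derivation in the sense of \cite{Sa}. Notice
that $\varphi(au)=\bar a^p$.

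\begin{lemma}\label{existence}
Normal derivatives exist, and they extend to localizations of $R$. If $\varphi$
and $\varphi^*$ are two of them, then $\varphi(g)-\varphi^*(g)$ lies in the
ideal generated by the elements $(\partial\bar g)^p$, where $\partial$ runs over
the derivations of $B$.
\end{lemma}

\begin{proof}
Let $F_*B$ denote $B$ as a module over itself through Frobenius. The ring
$W_2(B)$ of Witt vectors of length two is a square zero extension of $B$ by
$F_*B$. Let $B_\lambda$ be its pushout along multiplication by $\lambda$.
Explicitly, $B_\lambda=B\times B$ with
\begin{align*}
(a,a')+(b,b')&=(a+b,\ a'+b'-\lambda P(a,b)),\\
(a,a')\cdot(b,b')&=(ab,\ a^pb'+b^pa').
\end{align*}
In this ring $p=(0,\lambda)$. A normal derivative is the same as a ring
homomorphism $R\to B_\lambda$ of the form $a\mapsto(\bar a,\varphi(a))$ which
sends $u$ to $(0,1)$.

The ring $S=(R/u^2)\times_BB_\lambda$ is a square zero extension of $B$ by
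$Bu\oplus F_*B$. The elements $(bu,(0,b^p))$, for $b\in B$, form an ideal $N$ of
$S$, and $N$ contains $p$. So $S/N$ is an $\FF_p$-algebra. Since $k$ is perfect,
$B$ is formally smooth over $\FF_p$. Therefore $S/N\to B$ has a ring section.
The preimage in $S$ of the image of this section is an extension of $B$ by $N$,
so it maps isomorphically onto $R/u^2$. It is the graph of the required
homomorphism.

An element of $B_\lambda$ is a unit if its first coordinate is a unit. This
gives the extension to localizations.

Finally, $\varphi-\varphi^*$ is additive and vanishes on $uR$. So it induces a
derivation $\theta:B\to F_*B$, which vanishes on the perfect field $k$. In
\'etale coordinates $x_j$ we get
$\theta(b)=\sum_j(\partial b/\partial x_j)^p\,\theta(x_j)$.
\end{proof}

\begin{lemma}\label{criterion}
Let $x$ be a point of $D$. Let $\fm$ and $\bar\fm$ be the maximal ideals of
$\OO_{W,x}$ and $\OO_{D,x}$, and let $\varphi$ be a normal derivative on
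$\OO_{W,x}$. Suppose that $\bar g\in\bar\fm^2$. Then $g\in\fm^2$ if and only if
$\varphi(g)\in\bar\fm^p$.
\end{lemma}

\begin{proof}
The polynomial $P$ is homogeneous of degree $p$, so the defining rules give
$\varphi(\fm^2)\subset\bar\fm^p$. Write $g=h+au$ with $h\in\fm^2$. Then
$\varphi(g)=\varphi(h)+\bar a^p$. Since $u\notin\fm^2$, both conditions are
equivalent to $a\in\fm$.
\end{proof}

Let $\JJ$ be an ideal on $W$ with $J=\JJ\OO_D\neq0$. Let $\Delta$ be generated
by $J$ and the first derivatives of its elements. Locally, choose generators $g$
of $\JJ$ and a normal derivative $\varphi$, and put
$$\Phi=\Delta^p+(\varphi(g)).$$
On $\JJ$, and modulo $J^p$, the map $\varphi$ is additive and satisfies
$\varphi(ag)=\bar a^p\varphi(g)$. So $\Phi$ does not depend on the generators.
By Lemma \ref{existence} it does not depend on $\varphi$. If $u$ is multiplied
by a unit $\gamma$, we can replace $\varphi$ by $\bar\gamma^{-p}\varphi$. Hence
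$\Phi$ is a coherent ideal on all of $D$. We put
$$\CC=J^p+\Phi^2.$$

\begin{theorem}\label{coefficient}
Let $D_n\to\dots\to D$ be a permissible sequence for $(\CC,2p)$. The same
centers define a permissible sequence $W_n\to\dots\to W$ for $(\JJ,2)$, in which
$D_i$ is the strict transform of $D$. For each $i$, the sets $\Sing(\CC_i,2p)$
and $D_i\cap\Sing(\JJ_i,2)$ have the same points.
\end{theorem}

\begin{proof}
Suppose that the first $i$ blow-ups are permissible for $(\JJ,2)$. We prove the
last assertion for $i$. By (\ref{ordertwo}), it implies that the next blow-up is
permissible too.

Let $x$ be a point of $D_i$. Choose a normal derivative $\varphi$ near its image
in $W$, and extend it to the local ring of the generic point of $D$. Let
$G=z_0\cdots z_{i-1}$, where $z_j$ is an element of the ideal of $C_j$ which
generates the exceptional ideal at the image of $x$. No $z_j$ vanishes
identically on $D_j$.

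We claim that $\varphi_i=\bar G^p\varphi$ maps $\OO_{W_i,x}$ into $\OO_{D_i,x}$,
and that $\varphi(G)\in\OO_{D_i,x}$. The map $\varphi_i$ satisfies the rules of
a normal derivative for the equation $u/G$ of $D_i$, with $\lambda$ replaced by
$\bar G^p\lambda$. So it suffices to check regularity on ring generators.
Consider one further blow-up, with $y,z\in\fc$ and
$\varphi_{i+1}=\bar z^p\varphi_i$. The product rule gives
$$\varphi_{i+1}(y/z)=\varphi_i(y)-(\bar y/\bar z)^p\varphi_i(z),\qquad
\varphi(zG)=\bar z^p\varphi(G)+\varphi_i(z).$$
The claim follows by induction.

For a generator $g$ of $\JJ$, write $g=G^2g_i$. The product rule gives
\begin{equation}\label{phiformula}
\frac{\varphi(g)}{\bar G^p}=\varphi_i(g_i)+2\bar g_i^{\,p}\varphi(G).
\end{equation}
By this formula and Lemma \ref{giraud}, $\Phi_i=\bar G^{-p}\Phi\OO_{D_i}$ is an
ideal. We have $\CC_i=(\bar g_i)^p+\Phi_i^2$. Thus $x\in\Sing(\CC_i,2p)$ if and
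only if all $\bar g_i$ lie in $\bar\fm^2$ and $\Phi_i\subset\bar\fm^p$.

If some $\bar g_i$ is not in $\bar\fm^2$, then $x$ belongs to neither of the two
sets. Suppose that all $\bar g_i$ lie in $\bar\fm^2$. Then
$\bar G^{-1}\Delta\subset\bar\fm$ by Lemma \ref{giraud}. So by
(\ref{phiformula}), $\Phi_i\subset\bar\fm^p$ if and only if all $\varphi_i(g_i)$
lie in $\bar\fm^p$. By Lemma \ref{criterion}, this holds if and only if
$\JJ_i\subset\fm^2$.
\end{proof}

\begin{corollary}\label{layer}
Let $W$, $D$, $\epsilon$, $X$ and $m$ be as in Proposition \ref{represent}. Let
$E$ be a boundary on $W$ which cuts out an snc family on $D$. Then there is a
sequence of admissible blow-ups, with centers lying in $D_i\cap\Sigma_m(X_i)$,
such that $D_n\cap\Sigma_m(X_n)=\emptyset$.
\end{corollary}

\begin{proof}
Let $\JJ$ be given by Proposition \ref{represent}. If $\epsilon=0$, apply
$\OR(k)$ to $(\JJ,2)$. If $\epsilon=1$, apply $\OR(k)$ to $(\CC,2p)$ on the pair
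$(D,E|_D)$, and use Theorem \ref{coefficient}. The boundary of $D_i$ is the
restriction of the boundary of $W_i$. So the blow-ups of $W$ are admissible by
Lemma \ref{nc}.
\end{proof}

\section{Singularities in the closed fibers}\label{special}

The following proposition treats one power of $\pi$.

\begin{proposition}\label{round}
Let $(W,E)$ be a pair with $W$ flat over $A$. Let $X\subset W$ be a closed
subscheme with $e(X,x)\leq m$ at all points. Then there is a sequence of
admissible blow-ups, with centers lying in $\Sigma_m(X_i)$, such that
$$\GG_n^2\,\OO_{X_n,x}\subset\pi\,\OO_{X_n,x}
\quad\text{for all }x\in\Sigma_m(X_n).$$
\end{proposition}

\begin{proof}
By Lemma \ref{localform}, the bound $e\le m$ persists under such blow-ups. We
may stop as soon as the closed fiber of $X_i$ is empty.

{\it Step 1.} Let $Z=X\cap V(\pi)$. By Lemma \ref{embedding}, we embed $Z$ in a
smooth $k$-variety of dimension greater than $m$, with matching boundary.
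Corollary \ref{layer}, with $\epsilon=0$, gives a sequence with centers lying in
$\Sigma_m(Z_i)$ which ends with $\Sigma_m(Z_s)=\emptyset$. We transfer it to
$W$.

Put $L_i=\GG_i^2\otimes\OO_{X_i}$. We claim that $Z_i$ is the zero scheme in
$X_i$ of a section $u_i$ of $L_i$ whose image under the natural map
$L_i\to\OO_{X_i}$ is $\pi$. For $i=0$ we take $u_0=\pi$.

Assume the claim for $i$. Along $C_i$, both $Z_i$ and $X_i$ have embedding
dimension $m$. In particular $C_i$ lies in $\Sigma_m(X_i)$. Work locally,
trivialize $L_i$, and write the ideal of $X_i$ as $(\ell,f)$ as in Lemma
\ref{localform}. That lemma also applies to $Z_i$, with the same $\ell$. So
$u_i$ has a lift $\tilde u\in\fc^2$, and
$$Z_{i+1}=V(\ell/z,\ f/z^2,\ \tilde u/z^2).$$
Two such lifts differ by an element of $\fc^2$ which vanishes on $X_i$. Its
quotient by $z^2$ vanishes on $X_{i+1}$, by the definition of that transform.
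Hence the functions $\tilde u/z^2$ glue to a section $u_{i+1}$ of $L_{i+1}$.
This proves the claim.

{\it Step 2.} Apply Lemma \ref{embedding} to $X_s\subset W_s$, taking $u=u_s$
and taking for $g$ the natural map $L_s\to\OO_{X_s}$. We obtain $X_s\subset W^*$
and a divisor $D$, of dimension at least $m$, with $D\cap X_s=Z_s$. By Step 1,
$e(Z_s,x)\leq m-1$ at all points. So Corollary \ref{layer} applies with
$\epsilon=1$. We transfer the resulting sequence to $W_s$.

Let $\GG'$ be the product of the exceptional ideals of Step 2. Its image in
$\OO_{X_n}$ is the same for both ambient schemes, by Lemma \ref{transfer}. All
centers of Step 2 lie in the strict transforms of $D$. So the ideal of $D$ pulls
back to the product of $\GG'$ and the ideal of the last strict transform.

A point $x\in\Sigma_m(X_n)$ does not lie on this strict transform. Hence $u_s$
generates $\GG'\OO_{X_n,x}$, and $\pi$ generates $\GG_s^2\GG'\OO_{X_n,x}$. This
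ideal contains the image of $\GG_n^2=(\GG_s\GG')^2$.
\end{proof}

We now return to the general Dedekind domain $A$.

\begin{theorem}\label{verticalresolution}
Let $(W,E)$ be a pair with $W$ flat over $A$. Let $X\subset W$ be a flat closed
subscheme whose generic fiber is smooth of pure dimension. Then there is a
sequence of admissible blow-ups, with vertical centers lying over the singular
locus of $X$, such that the strict transform of $X$ is regular. If $X$ is
contained in a regular divisor $H$, then all centers lie in the strict
transforms of $H$.
\end{theorem}

\begin{proof}
The scheme $X$ is smooth over a dense open subset of $\Spec A$. So by Remark
\ref{localize} we may assume that $A$ is a discrete valuation ring, and we use
the conventions of Section \ref{embdim}. At every point, $X$ has dimension
$d=\dim X_K+1$. Let $m$ be the largest value of $e(X,x)$. If $m=d$, then $X$ is
regular. Assume that $m>d$. By induction it suffices to make $\Sigma_m$ of the
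strict transform empty.

Cover $\Sigma_m(X)$ by finitely many affine open sets of $W$, in each of which
$X$ is contained in a connected regular subscheme $V=V(\ell)$ of dimension $m$.
Each $V$ is flat over $A$, because $X$ is. Let $\fb$ be the ideal of $X$ in $V$.
The scheme $X_K$ is smooth and has positive codimension in the smooth scheme
$V_K$. So the elements $f$ and $\delta f$, where $f\in\fb$ and $\delta$ is an
$A$-derivation of $\OO_V$, have no common zero on $V_K$. Hence there is an
integer $N$, which we take to be the same for all $V$, such that
\begin{equation}\label{jacobian}
\pi^N\in(f,\delta f).
\end{equation}

Now apply Proposition \ref{round} $2N$ times in succession, each time to the
transform of weight two produced by the previous application. Let $W_n\to W$ be
the whole sequence. Since all centers lie in the sets $\Sigma_m(X_i)$, each
$\Sigma_m(X_{i+1})$ maps into $\Sigma_m(X_i)$. In particular the centers lie
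over the singular locus of $X$.

Let $x\in\Sigma_m(X_n)$, and let $G$ generate $\GG_n$ at $x$. Multiplying the
$2N$ inclusions given by Proposition \ref{round}, we get
\begin{equation}\label{lower}
G^2\in\pi^{2N}\OO_{X_n,x}.
\end{equation}

The image of $x$ lies in one of the schemes $V$. By repeated use of Lemma
\ref{localform}, $X_n$ is defined in the strict transform $V_n$ by the ideal
$G^{-2}\fb$. Since $V_n$ is regular of dimension $m$, this ideal is contained in
$\fm_x^2$. By Lemma \ref{giraud}, all $f/G$ and $\delta f/G$ vanish at $x$. So
(\ref{jacobian}) gives
\begin{equation}\label{upper}
\pi^N\in G\,\fm_x.
\end{equation}

By (\ref{lower}) and (\ref{upper}), we have $\pi^{2N}\in\pi^{2N}\fm_x$ in
$\OO_{X_n,x}$. Hence $\pi^{2N}=0$ in this local ring. The strict transform of
$X$ is a flat closed subscheme of $X_n$, so it cannot pass through $x$. Thus its
embedding dimension is less than $m$ at every point.

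For the last assertion, let $h$ be an equation of the strict transform of $H$ at
some stage. If $h$ vanishes on $X_i$, then it vanishes on the center, and $h/z$
vanishes on $X_{i+1}$. The assertion follows by induction.
\end{proof}

\section{Normal crossings}\label{crossings}

In this section the nonempty members of each boundary are connected. This
property is preserved by admissible blow-ups.

\begin{lemma}\label{adddivisor}
Let $(W,E)$ be a pair with $W$ connected and flat over $A$. Let $H$ be a
horizontal prime divisor such that $H_K$, together with $E_K$, forms an snc
family on $W_K$. Then there is a sequence of admissible blow-ups, with vertical
centers lying over $H$, after which the strict transform of $H$, together with
the boundary, forms an snc family.
\end{lemma}

\begin{proof}
We keep the same letters for strict transforms. By Theorem
\ref{verticalresolution} we may assume that $H$ is regular. All further centers
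will be vertical and contained in $H$. So $H$ stays regular, and no new
horizontal member of the boundary appears.

For a set $S$ of horizontal members, let $Y_S$ be their intersection, with
$Y_\emptyset=W$. Consider the following condition.
\begin{itemize}
\item[$(*_S)$] Along $H\cap Y_S$, the family consisting of $H$, the members of
$S$ and all vertical members is an snc family.
\end{itemize}
Suppose that $(*_S)$ holds. By Lemma \ref{nc}, the center of an admissible
blow-up which is contained in $H$ has normal crossings with this family along
$H\cap Y_S$. So $(*_S)$ is preserved. It therefore suffices to achieve $(*_S)$
for one set $S$ at a time.

Fix $S$ and put $Y=Y_S$. Let $T$ be the closure of $(H\cap Y)_K$. By Theorem
\ref{verticalresolution} we may assume that $T$ is regular.

Choose a nonzero $a\in A$ which vanishes on all vertical members, and such that
$H\cap Y=T$ over $A[1/a]$. By Theorem \ref{verticalideals}, we resolve
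$(I_T+(a),1)$. The centers lie in the strict transforms of $T$, so $T$ stays
regular. Apply Lemma \ref{nc} to the family formed by local coordinate
hypersurfaces defining $T$ and by the new members of the boundary. By induction,
it shows that the new members cut out an snc family on $T$.

At the end, $a$ generates $\GG_n$ near $T$. Hence, near $T$, the set $V(a)$ is
the union of the new members. In particular, no other vertical member meets $T$.

On the components of $Y$ which meet $T$, the scheme $H\cap Y$ is a divisor
$T+\sum n_jB_j$, where the $B_j$ are prime divisors contained in $V(a)$. Suppose
that $B_j$ meets $T$ and that $n_j>0$. Then $B_j$ is a connected component of
$Y\cap F$ for a vertical member $F$. So $B_j$ is a center which has normal
crossings with the boundary, and it is contained in $H$.

Blowing up $B_j$ does not change $Y$ or $T$. On $Y$, the exceptional divisor
cuts out $B_j$, the divisors cut out by $F$ and by $H$ both decrease by $B_j$,
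and the other vertical members are unchanged. So $n_j$ drops by one, and the
vertical members still cut out an snc family on $T$.

After finitely many such blow-ups, $H\cap Y$ is the disjoint union of $T$ and a
vertical scheme $Z$. Resolve $(I_Z,1)$ by Theorem \ref{verticalideals}. Over
$Z$, the transforms of weight one are the intersections of the strict transforms
of $H$ and of the members of $S$. So the centers lie in $H$, and at the end
$H\cap Y=T$ as schemes.

Now $T$ is regular of codimension $|S|+1$, and the vertical members cut out an
snc family on it. This is $(*_S)$.
\end{proof}

\section{Resolution of arithmetic schemes}\label{final}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $A$ be a Dedekind domain of characteristic zero which is not a field.
Suppose that the residue field $k$ of every maximal ideal of $A$ is perfect of
positive characteristic and satisfies $\OR(k)$. Then statements {\rm (1)},
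{\rm (2)} and {\rm (3)} of Section \ref{statement} hold, in all dimensions.
\end{theorem}

\begin{proof}
We begin with (2). If $W$ is vertical, it is a smooth variety over a residue
field $k$, and we apply $\OR(k)$ to $(I,1)$. So assume that $W$ is flat.

By Theorem \ref{char0}, the marked ideal $(I_K,1)$ has a resolution on $W_K$.
Let $X$ be the closure of its first center. By Theorem \ref{verticalresolution},
with empty boundary, we make $X$ regular by blowing up vertical centers over
$X$. Then we blow up the strict transform of $X$. We treat the later centers in
the same way. All these blow-ups have regular centers over $V(I)$, and on the
generic fiber they give the chosen resolution.

We may therefore assume that $I_K$ defines a divisor supported on an snc family.
Let $H_1,\dots,H_r$ be the closures of its components. Since $W$ is regular,
$$I=J\cdot\prod_j I_{H_j}^{n_j},$$
where $J$ contains a nonzero element of $A$. Starting from the empty boundary,
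we resolve $(J,1)$ by Theorem \ref{verticalideals}. The pull-back of $I$ is now
invertible, and its zeros lie on the boundary and on the strict transforms of
the $H_j$. By Lemma \ref{adddivisor} we add these strict transforms to the
boundary, one after another. This proves (2).

For (1), it suffices to find a projective resolution which is an isomorphism
over the regular locus, since we can then apply (2) to the preimage of the
singular locus. Passing to the disjoint union of the irreducible components, we
may assume that $X$ is integral.

Suppose that $X$ is vertical. Embed it as a closed subscheme of an open subset
of a projective space of large dimension over a residue field. If its largest
embedding dimension $m$ exceeds $\dim X$, apply Corollary \ref{layer} with
$\epsilon=0$ and pass to the strict transform. This lowers $m$ by blow-ups over
the singular locus, and we conclude by induction.

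Suppose that $X$ is flat. Resolve $X_K$ by blow-ups with centers over its
singular locus, and blow up the closures of these centers. We get a projective
birational morphism $X_1\to X$ which is an isomorphism over the regular locus of
$X$, and $X_1$ has smooth generic fiber. Now embed $X_1$ as a closed subscheme
of an open subset of some $\PP^n_A$, and apply Theorem \ref{verticalresolution}.
This proves (1).

For (3), let $X$ be the closure of $Y$ in some $\PP^n_A$. By Theorem
\ref{verticalresolution} we may assume that $X$ is regular, with the same
generic fiber. Choose a nonzero $a\in A$ such that $X$ is smooth over $A[1/a]$,
and resolve $(a\OO_X,1)$ by Theorem \ref{verticalideals}. The fibers over $V(a)$
are then supported on the boundary, and the other fibers are smooth.
\end{proof}

\begin{remark}
The proof uses $\OR(k)$ only for $b=1$, $b=2$ and $b=2p$. For a given $X$ it
uses only finitely many residue fields. However, the auxiliary varieties have
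larger dimension than $X$. So the hypothesis is needed in all dimensions, even
when $\dim X$ is fixed.
\end{remark}

We close with the consequence for valuations.

\begin{corollary}
Let $A$ be as in Theorem \ref{main}. Let $R$ be a domain of finite type over
$A$, let $V$ be a valuation ring of its quotient field which contains $R$, and
let $f_1,\dots,f_s$ be nonzero elements of $R$. Then there is a regular local
ring $S$, essentially of finite type over $R$ and dominated by $V$, with an
r.s.p.\ in which every $f_j$ is a monomial times a unit.
\end{corollary}

\begin{proof}
Apply (1) to $\Spec R$, and then apply (2) to the ideal generated by
$f_1\cdots f_s$. The resulting scheme is proper over $\Spec R$, so $V$ has a
center on it. Let $S$ be the local ring of this center. The product of the $f_j$
is a monomial times a unit in $S$. Since $S$ is factorial, so is each $f_j$.
\end{proof}

\end{document}
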